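# Beyond the Coverage Bound: Inapproximability of Continuous $k$-means and $k$-median in $\ell_1$ and $\ell_2$

Claude

*Autonomous unpublished manuscript*

## Abstract

In the continuous versions of $k$-means and $k$-median, centers may be placed anywhere in space. Cohen-Addad, Karthik, and Lee (SODA '22) obtained strong inapproximability results for these problems under the dense Johnson Coverage Hypothesis ($\mathsf{JCH}^*$). They asked whether their factor $1+1/e$ for Euclidean $k$-means can be exceeded.

We exceed all of their factors for the continuous problems, without using that hypothesis. We give a randomized polynomial-time reduction from Unique Games. Combined with the recent Unique Games Theorem, it shows that unless $\mathsf{NP}\subseteq\mathsf{BPP}$, no polynomial-time algorithm achieves the following factors, even in $O(\log n)$ dimensions:

- **Euclidean metric:** $1.39$ for $k$-means and $1.16$ for $k$-median. The factors under $\mathsf{JCH}^*$ were $1.36$ and $1.08$.
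- **$\ell_1$ and Hamming metrics:** $2.28$ for $k$-means and $1.416$ for $k$-median. The factors under $\mathsf{JCH}^*$ were $2.10$ and $1.36$.

The main tool lifts a hypergraph into a nonlinear code with only polynomial blow-up. The lift preserves the coverage gap and rules out the large, cheap clusters present in earlier embeddings.

## 1 Introduction

Most hardness results for clustering start from a covering problem. Elements become points, sets become intended centers, and an uncovered element pays more than a covered one. When centers must come from a given list, it suffices to control the distances from the points to that list. When centers are unrestricted, the reduction must also control every other location in space.

**Hardness of Continuous Clustering.** Euclidean $k$-means was shown to be APX-hard in [ACKS15], and the factor was improved in [LSW17] and [CK19]. For Euclidean $k$-median, APX-hardness was obtained in [CKL22] and, under the Unique Games Conjecture (UGC), in [BGJ21]. The factors of [CKL22] become much larger under $\mathsf{JCH}^*$ (see Table 1). On the algorithmic side, Euclidean $k$-means admits a $(3+\ln2+\varepsilon)$-approximation [ACC+26].

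**Technical Barriers.** In the embedding of [CKL22], points are $z$-sets and intended centers are $(z-1)$-sets. A center placed at a $(z-2)$-set serves all supersets of that set at Hamming distance $2$. An uncovered point can therefore be charged only $2$, and a $1/e$ fraction of uncovered points gives the factor $1+1/e$.

Anand and Lee [AL24] passed the analogous barrier for $k$-median in general finite metrics, reaching $1.416$ under UGC. They use covering instances in which each element lies in few sets, so that an unintended center can replace only a few intended ones. Their analysis takes place in the shortest-path metric of the incidence graph, which need not embed in $\ell_1$ or $\ell_2$. This raises the following question.

> *Can a hard covering instance be placed in $\ell_1$ or $\ell_2$, in polynomial time, so that no location in space replaces more than a few intended centers?*

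### 1.1 Our Results

**Theorem 1.1.** *Given $n$ points in $O(\log n)$ dimensions and an integer $k$, it is NP-hard under randomized polynomial-time reductions to approximate:*

- *continuous $k$-means within $1.39$ in the $\ell_2$-metric, and within $2.28$ in the $\ell_1$- and Hamming metrics;*
- *continuous $k$-median within $1.16$ in the $\ell_2$-metric, and within $1.416$ in the $\ell_1$- and Hamming metrics.*

| | $\ell_2$ $k$-means | $\ell_2$ $k$-median | $\ell_0,\ell_1$ $k$-means | $\ell_0,\ell_1$ $k$-median | Assumption |
|---|---|---|---|---|---|
| [CK19] | 1.07 | – | 1.21 ($\ell_0$) | 1.07 | UGC |
| [CKL22] | 1.06 | 1.015 | 1.16 | 1.06 | $\mathsf{NP}\not\subseteq\mathsf{BPP}$ |
| [CKL22] | 1.36 | 1.08 | 2.10 | 1.36 | $\mathsf{JCH}^*$ |
| This paper | **1.39** | **1.16** | **2.28** | **1.416** | $\mathsf{NP}\not\subseteq\mathsf{BPP}$ |

*Table 1: Inapproximability of continuous clustering in $O(\log n)$ dimensions.*

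Open Problems 5.6 and 5.8 of [CKL22] concern the factors $1+1/e<1.368$ for Euclidean $k$-means and $1+(\sqrt2-1)/e<1.153$ for Euclidean $k$-median. Theorem 1.1 exceeds both.

The proof uses the Unique Games Theorem, from the preprint [Ope26], as a black box. Without that result, Theorem 1.1 holds under UGC. We do not obtain a deterministic reduction or matching algorithms.

#### 1.1.1 Lifting a Hypergraph into a Code

Our intended centers are words of a random code, and each point to be clustered corresponds to $11$ codewords on a common line. The code is defined by quadratic equations that are affine along these lines. Once two words of a line are in the code, the whole line is. Lines are therefore plentiful, even though their length is essentially the distance of the code. The quadratic terms prevent many parallel lines from gathering in one ball, as they would in a linear code.

We label a sparse random set of codewords by vertices of the hard hypergraph and keep tuples that spell a hyperedge. This preserves the coverage gap and leaves at most $11$ intended centers on any line.

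#### 1.1.2 Bounding the Value of One Center

Apart from a constant number of exceptions, a center helps a point only by being close to one of that point's $11$ codewords. It then remains to bound how close one location can be to many codewords. We express this as a *packing inequality*. Theorem 4.4 converts any such inequality into a hardness factor, and we prove packing inequalities for both norms.

### 1.2 Organization of the Paper

Section 2 fixes notation and states the starting hardness result. Section 3 constructs the lift, and Section 4 proves Theorem 1.1. Section 5 proves the starting result in the form we need. Section 6 lists open problems.

## 2 Preliminaries

**Notation.** Throughout, $r=11$. The $o(\cdot)$ notation refers to the size $N$ of the input hypergraph tending to infinity. "With high probability" means with probability $1-o(1)$.

**Clustering Objectives.** Let $p,z\in\{1,2\}$. The cost of centers $x_1,\dots,x_k\in\mathbb R^d$ for a point set $P$ is $\sum_{a\in P}\min_i\|a-x_i\|_p^z$. The case $z=1$ is $k$-median and the case $z=2$ is $k$-means. We use the standard inequality
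$$\sum_{i=1}^j\|a_i-x\|_2^2\ge\frac1j\sum_{i<i'}\|a_i-a_{i'}\|_2^2. \tag{1}$$

**Hypergraph Vertex Coverage.** An instance consists of a set $V$ of size $N$ and an explicit distribution $\mathcal D$ on $r$-tuples of distinct elements of $V$. The following is a version of the coverage hardness of Anand and Lee [AL24].

**Theorem 2.1.** *For every $\varepsilon>0$, it is NP-hard to distinguish between:*

- ***Completeness:*** *Some $U\subseteq V$ of size $N/10$ meets a tuple drawn from $\mathcal D$ with probability at least $1-\varepsilon$.*
- ***Soundness:*** *Every $f:V\to[0,1]$ satisfies $\mathbb E_{\mathcal D}\prod_{i=1}^r f(v_i)\ge(\mathbb E_{v\in V}f(v))^r-\varepsilon$.*

## 3 Gadget Construction via Codes with Many Lines

Let $\delta\le1/100$ be the reciprocal of an integer. Fix a prime $q\ge r^2/\delta$, and set
$$K=4/\delta,\qquad m=q^{K^3},\qquad T=\lceil\log_2N\rceil.$$
Only $T$ depends on the input.

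### 3.1 Words, Lines, and the Code

The set of *positions* is $\Omega=[T]\times[m]$. It is divided into $T$ *blocks* $\{t\}\times[m]$. A *word* is an element of $\mathbb F_q^\Omega$.

For a word $y$, let $\lambda(y)$ be the vector listing all coordinates $y_\omega$, followed by all products $y_\omega y_{\omega'}$ for distinct positions $\omega,\omega'$ in a common block. For a nonempty set $S$ of words:

- $\dim S$ is the dimension of the affine span of $\lambda(S)$ over $\mathbb F_q$;
- $\operatorname{var}S$ is the set of positions at which the words of $S$ do not all agree.

Dependence and independence of words always refer to affine dependence of their images under $\lambda$.

A *line* is a set $\{y+\tau v:\tau\in\mathbb F_q\}$, where $v\ne0$ has at most one nonzero entry in each block. The line is *full* if $v$ can be taken to be a $0/1$ vector with exactly one $1$ in each block. The support of $v$ is the set of *moving positions*. Each word lies on exactly $m^T$ full lines and on at most $(mq)^T$ lines.

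**Fact 3.1.**

1. *The map $\lambda$ takes each line bijectively onto an affine line.*
2. *A set of at least three words that has dimension $1$ lies on a line.*
3. *If two full lines have parallel images, then they have the same moving positions and agree at all other positions.*

*Proof.* At most one factor of each product $y_\omega y_{\omega'}$ changes along a line, which gives (1).

For (2), let $y$ and $y+v$ be in the set. Any third word has image $(1-\tau)\lambda(y)+\tau\lambda(y+v)$ with $\tau\ne0,1$, so it equals $y+\tau v$. Comparing product coordinates gives $\tau(\tau-1)v_\omega v_{\omega'}=0$ for distinct $\omega,\omega'$ in a block.

For (3), the direction of the image begins with $v$, which determines the moving positions and the scaling. If $\omega$ is moving, the entry of this direction for the product $y_\omega y_{\omega'}$ is $y_{\omega'}$. ∎

Set $h=\lceil(1-\delta)T\log_qm\rceil$ and $D=m^Tq^{-h}$, so that
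$$D\ge m^{\delta T}/q=q^{4K^2T-1}.\tag{2}$$
Choose a uniformly random affine map $A$ into $\mathbb F_q^h$, and define the code
$$\mathcal C=\{y:A(\lambda(y))=0\}.$$
Every nonempty set $S$ of words satisfies
$$\Pr[S\subseteq\mathcal C]=q^{-h(\dim S+1)}.\tag{3}$$
By Fact 3.1, a line containing two codewords lies in $\mathcal C$.

Let $\deg y$ be the number of full lines in $\mathcal C$ through $y$. Call a codeword $y$ *good* if:

- every $S\subseteq\mathcal C$ with $y\in S$ and $|S|\le K+1$ satisfies $|\operatorname{var}S|\ge(1-2\delta)T\dim S$; and
- at most $Tq^TD$ lines in $\mathcal C$ pass through $y$.

The first condition is an analogue of a bound on generalized Hamming weights [Wei91]. We obtain it by the first-moment argument familiar from random linear codes [ZP81].

**Lemma 3.2.** *With high probability, $|\mathcal C|=(1+o(1))q^{mT-h}$, all but $o(|\mathcal C|)$ codewords are good, and*
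$$\sum_{y\in\mathcal C}|\deg y-D|=o(D|\mathcal C|).\tag{4}$$

*Proof.* By (3), the events $y\in\mathcal C$ are pairwise independent, which gives the size estimate.

Now condition on $y\in\mathcal C$. Each line through $y$ lies in $\mathcal C$ with probability $q^{-h}$. Two distinct lines through $y$ together have dimension $2$, so these events are pairwise independent. Hence $\mathbb E|\deg y-D|\le\sqrt D$. By Markov's inequality, the second goodness condition fails with probability at most $1/T$.

For $b\le KT$, the number of sets $S\ni y$ with $|S|\le K+1$ and $|\operatorname{var}S|=b$ is at most
$$\binom{mT}{b}q^{Kb}\le m^b\,(eq^{K^2})^T.$$
Such a set of dimension $d$ lies in $\mathcal C$ with conditional probability at most $m^{-(1-\delta)Td}$. A violation of the first condition requires $1\le d\le K$ and $b<(1-2\delta)Td$. The total probability of a violation is therefore at most $K^2T(eq^{K^2}m^{-\delta})^T=o(1)$.

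Summing these bounds over $y$ and applying Markov's inequality completes the proof. ∎

### 3.2 Sampling Preserves Soundness

The next lemma is a transference statement in the spirit of [CG16, Sch16]. Its proof uses small fingerprints, as in the container method [BMS15, ST15]. A hypergraph is *linear* if any two edges share at most one vertex.

**Lemma 3.3.** *Let $\mathcal G$ be a linear $r$-uniform hypergraph with $M$ edges on a set $X$. Suppose $X$ is partitioned into $X_1,\dots,X_N$, and no edge meets a part twice. Suppose every $U\subseteq X$ contains at least $((|U|/|X|)^r-\beta)M$ edges. Let $\theta\in(0,1)$ satisfy*
$$\min\{\theta|X|,\ \theta^{r-1}M/|X|\}\ge(N\ln|X|)^{5r}.$$
*Let $R$ contain each element of $X$ independently with probability $\theta$. Then, with high probability, every $U\subseteq R$ contains at least $((|U|/|R|)^r-\beta-o(1))\theta^rM$ edges.*

*Proof.* For $f:X\to[0,\infty)$ and $\alpha\in[0,r]$, write $\bar f$ for the average of $f$, and put
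$$\Psi_\alpha(f)=\frac1M\sum_e\prod_{x\in e}f(x)-\alpha\bar f.$$
This expression is multilinear. The hypothesis therefore gives, for every $f:X\to[0,1]$,
$$\Psi_\alpha(f)\ge\min_{\mu\in[0,1]}(\mu^r-\alpha\mu)-\beta.\tag{5}$$

Let $\nu=\mathbf 1_R/\theta$. With high probability $\bar\nu=1+o(1)\le2$. We will turn any $0\le f\le\nu$ into a $0/1$ function, one part at a time, while increasing $\Psi_\alpha$ by only $o(1)$.

Fix a part $X_j$. For $x\in X_j$, define
$$g_f(x)=\frac{|X|}{M}\sum_{e\ni x}\ \prod_{x'\in e\setminus\{x\}}f(x').$$
This does not depend on the values of $f$ on $X_j$. The terms of $\Psi_\alpha(f)$ that do depend on those values sum to $|X|^{-1}\sum_{x\in X_j}f(x)(g_f(x)-\alpha)$.

Put $\psi(t)=\min\{t-\alpha,0\}$. If $f\le\nu$ on $X_j$, then replacing $f$ on $X_j$ by the indicator of $\{g_f<\alpha\}$ increases $\Psi_\alpha$ by at most
$$Z(f)=\frac1{|X|}\sum_{x\in X_j}(1-\nu(x))\,\psi(g_f(x)).$$

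*Claim.* With high probability, $Z(f)\le O(N^{-2})$ simultaneously for all $j$, all multiples $\alpha\in[0,r]$ of $1/N$, and all $f:X\to[0,1/\theta]$ with $\bar f\le3$.

To prove the claim, let $Q=N^5\ln|X|/\theta$. First consider a fixed function $Q\mathbf 1_B$ with $|B|\le6|X|/Q$. The summands of $Z(Q\mathbf 1_B)$ are independent, have mean zero, and are bounded by $r/(\theta|X|)$. Their total variance is at most $r^2/(\theta|X|)$. Bernstein's inequality gives
$$\Pr[Z(Q\mathbf 1_B)>N^{-2}]\le\exp(-\Omega(\theta|X|/N^4)).$$
There are only $\exp(O(\theta|X|/N^5))$ choices of $(B,j,\alpha)$. So with high probability $Z(Q\mathbf 1_B)\le N^{-2}$ for all of them. Fix such an $R$ with $\bar\nu\le2$.

For a general $f$, form $B$ by including each $x$ independently with probability $f(x)/Q$. By Chernoff's bound, $|B|\le6|X|/Q$ except with probability $e^{-N}$.

Since $\mathcal G$ is linear, $g_{Q\mathbf 1_B}(x)$ is a sum of independent terms in $[0,\zeta]$, where $\zeta=Q^{r-1}|X|/M\le N^{-4}$. Its mean is $g_f(x)$, so its variance is at most $\zeta g_f(x)$. For $t'>0$ we have
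$$|\psi(t)-\psi(t')|\le2\sqrt r\,|\sqrt t-\sqrt{t'}|\le2\sqrt r\,|t-t'|/\sqrt{t'}.$$
Hence $\mathbb E_B|\psi(g_{Q\mathbf 1_B}(x))-\psi(g_f(x))|\le2\sqrt{r\zeta}$. This bound is trivial when $g_f(x)=0$. Since $|Z|\le3r$ always, we obtain
$$Z(f)\le N^{-2}+3re^{-N}+6\sqrt{r\zeta},$$
which proves the claim.

Now start from $f=\mathbf 1_U/\theta$ and make the $N$ replacements. Each intermediate function is at most $\max\{\nu,1\}$, so the claim applies to it. Thus (5) holds for $\mathbf 1_U/\theta$ up to an error $O(1/N)$. Take $\alpha$ within $1/N$ of $r(|U|/|R|)^{r-1}$. The lemma follows from the convexity of $\mu^r$. ∎

### 3.3 The Lifting Theorem

A *client* is a set of $r$ words on a full line. We call these words its *members*.

**Theorem 3.4.** *Let $0<\varepsilon\le\delta$. A randomized polynomial-time algorithm maps an instance of Theorem 2.1 to an integer $n_0$ and a family of $n$ clients on distinct full lines. Let $F$ be the set of all members. With high probability, $n\ge2^T$, $|F|\le n_0=o(n)$, and the following hold.*

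- **(P1)** *Every $S\subseteq F$ with $\dim S\le K$ satisfies $|\operatorname{var}S|\ge(1-2\delta)T\dim S$.*
- **(P2)** *Every $S\subseteq F$ with $\dim S\le1$ has at most $r$ words.*
- **(P3)** *If the lines of two clients meet, their common word is a member of both.*
- ***Completeness:*** *Some set of at most $(0.1+\delta)n_0$ words meets all but $3\varepsilon n$ clients.*
- ***Soundness:*** *Every $U\subseteq F$ is disjoint from at least $((1-|U|/n_0)^r-5\delta)n$ clients.*

*Here (P1)–(P3) hold for every input, and the last two properties hold in the respective cases of Theorem 2.1.*

*Proof.*

**Construction.** There are $q^{mT}=N^{O(1)}$ words, so every step below takes polynomial time. Sample $\mathcal C$, and assume it satisfies Lemma 3.2. Put $X=\mathcal C\times V$.

For each full line $\ell\subseteq\mathcal C$, independently choose uniformly random distinct words $y_1,\dots,y_r\in\ell$ and a tuple $(v_1,\dots,v_r)\sim\mathcal D$. Create the edge
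$$e_\ell=\{(y_1,v_1),\dots,(y_r,v_r)\}.$$
The resulting hypergraph $\mathcal G$ is linear, and no edge meets a part $\mathcal C\times\{v\}$ twice. By (4), it has $M=(1+o(1))D|X|/(qN)$ edges.

Let $R\subseteq X$ contain each element independently with probability $\theta=D^{-2/21}$, and set $n_0=|R|$. The exponent is chosen so that
$$D\theta^{r-1}=D^{1/21},\qquad D\theta^r=D^{-1/21}.$$
Call a word $y$ *marked* if $(y,v)\in R$ for some $v$. Call an edge $e_\ell\subseteq R$ *clean* if:

1. every word of $\ell$ is good;
2. $R\cap(\ell\times V)=e_\ell$;
3. no other line in $\mathcal C$ that meets $\ell$ has $r$ marked words outside $\ell$.

Each clean edge gives one client, consisting of its $r$ words. By condition 2, each word of $F$ occurs in exactly one element of $R$. We may therefore regard $F$ as a subset of $R$.

**Structural Observations.** Property (P1) follows by applying goodness to an affine basis of $S$. Property (P3) follows from condition 3.

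For (P2), suppose that $r+1$ words of $F$ have dimension $1$. By Fact 3.1 they lie on a line $\ell'\subseteq\mathcal C$. One of them is a member of a client, say on the line $\ell$. If $\ell'=\ell$, condition 2 fails. Otherwise condition 3 fails.

Next we count clients. We have $\theta|X|\ge|\mathcal C|/D=(1+o(1))(q^m/m)^T$. Together with (2), this shows that $\theta$ meets the hypothesis of Lemma 3.3. Moreover, $m^T=o(\theta|X|)$ and $\theta|X|=o(\theta^rM)$.

Each edge of $\mathcal G$ meets at most $rm^T$ edges. By Chebyshev's inequality, any fixed set of $M'$ edges has $\theta^rM'\pm o(\theta^rM)$ of its edges inside $R$, with high probability.

By Lemma 3.2, only $o(M)$ lines violate condition 1. For any other line $\ell$, given $e_\ell\subseteq R$, condition 2 or 3 fails with probability at most
$$qN\theta+q\cdot Tq^TD\cdot(qN\theta)^r=o(1),$$
again by (2). Thus, with high probability, all but $o(\theta^rM)$ edges inside $R$ are clean, and $n=(1+o(1))\theta^rM$. This gives $n\ge2^T$ and $n_0=o(n)$.

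**Completeness.** Let $U\subseteq V$ be the promised set. With high probability, at most $2\varepsilon M$ edges of $\mathcal G$ avoid $\mathcal C\times U$, and $|R\cap(\mathcal C\times U)|\le(0.1+\delta)n_0$. The words occurring in this intersection then meet all but $3\varepsilon n$ clients.

**Soundness.** Fix $Y\subseteq X$. For each full line $\ell\subseteq\mathcal C$, let $f_\ell(v)=\Pr_{y\in\ell}[(y,v)\in Y]$. Sampling the words $y_i$ with replacement changes probabilities by at most $r^2/q\le\delta$. Hence
$$\Pr[e_\ell\subseteq Y]\ge\mathbb E_{\mathcal D}\prod_if_\ell(v_i)-\delta\ge(\mathbb E_vf_\ell(v))^r-2\delta.$$
By (4), the average of $\mathbb E_vf_\ell(v)$ over $\ell$ is $|Y|/|X|\pm o(1)$, uniformly in $Y$. By Jensen's inequality, the expected fraction of edges inside $Y$ is at least $(|Y|/|X|)^r-3\delta$.

The edges are independent and $M/|X|\to\infty$. Hoeffding's inequality and a union bound over the $2^{|X|}$ sets $Y$ show that, with high probability, $\mathcal G$ satisfies the hypothesis of Lemma 3.3 with $\beta=4\delta$. Apply the conclusion of that lemma to $R\setminus U$, and discard the $o(n)$ edges that are not clean. ∎

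## 4 Inapproximability of Continuous $k$-means and $k$-median

### 4.1 The Embedding

As in [CK19, CKL22], we replace each symbol of a word by a standard basis vector. A word $y$ becomes
$$\iota(y)=(e_{y_\omega})_{\omega\in\Omega}\in\{0,1\}^{qmT}.$$
A client becomes a point $a$ as follows. At each non-moving position, $a$ has the basis vector common to all members. At each moving position, $a$ has the zero vector if $p=1$, and the average of the members' $r$ distinct basis vectors if $p=2$.

Two clients cannot have the same moving positions and agree at all other positions. If they did, three of their members would have dimension $2$ and vary in only $T$ positions, contradicting (P1). So the client points are distinct. By Fact 3.1, no two client lines have parallel images.

Write $\Delta(a,x)=\|a-x\|_p^p/T$. A client $a$ and any of its members $y$ satisfy $\Delta(a,\iota(y))=\rho$, where
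$$\rho=1\ \text{ for }p=1,\qquad\rho=10/11\ \text{ for }p=2.$$

**Lemma 4.1.** *There is a constant $L=L(\delta,q)$ such that, for every $x\in\mathbb R^{qmT}$, all but $L$ clients $a$ satisfy*
$$\Delta(a,x)\ge\rho+\min\Big\{2,\ \min_{y\text{ a member of }a}\Delta(\iota(y),x)\Big\}-10\sqrt\delta.$$

*Proof.* Call a client *exceptional* if it violates the inequality, and let $j=1/\delta$. We exclude two configurations of $j$ exceptional clients $a_1,\dots,a_j$.

*Clients with a common member $y$.* Any two of their lines have dimension $2$ together. By (P1), they share at most $4\delta T$ moving positions. Let $u\in\mathbb R^\Omega$ be the average of the indicator vectors of the $j$ sets of moving positions. Then $\|u\|_2^2\le5\delta T$. Put $t=\Delta(\iota(y),x)$. We claim that
$$\frac1j\sum_i\Delta(a_i,x)\ge\rho+t-2\sqrt{5\delta t}.\tag{6}$$

For $p=2$, the average of the vectors $a_i-\iota(y)$ has norm at most $\|u\|_2$. Expanding the squares and applying Cauchy–Schwarz gives (6).

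For $p=1$, put $\xi_\omega=\min\{1,|1-x_{\omega,y_\omega}|\}$. Replacing $e_{y_\omega}$ by zero changes the distance to $x$ by $|x_{\omega,y_\omega}|-|1-x_{\omega,y_\omega}|\ge1-2\xi_\omega$. Since $\|\xi\|_2^2\le tT$, Cauchy–Schwarz applied to $\langle u,\xi\rangle$ gives (6).

The right side of (6) is at least $\rho+\min\{2,t\}-2\sqrt{10\delta}$. So these clients are not all exceptional.

*Clients whose lines together have dimension $2j-1$.* Among the positions at which their members vary, let $b_0,b_1,b_2$ count those that are moving for no client, for exactly one client, and for at least two clients. Then
$$b_1+2b_2\le jT,\qquad b_0+b_1+b_2\ge(1-2\delta)(2j-1)T,$$
where the second inequality is (P1).

A position of the first kind contributes at least $2(1-\delta)$ to $\sum_i\|a_i-x\|_p^p$. A position of the second kind contributes at least $\rho(1-\delta)$. Both bounds follow from the triangle inequality for $p=1$ and from (1) for $p=2$. Since $\rho\le1$,
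$$2b_0+\rho b_1\ge2(b_0+b_1+b_2)-(2-\rho)(b_1+2b_2)\ge(2+\rho-10\delta)jT.$$
The average of $\Delta(a_i,x)$ is therefore at least $2+\rho-13\delta$. Again these clients are not all exceptional.

*Counting.* Choose a maximal family of exceptional clients, of size $i$ say, whose lines together have dimension $2i-1$. By the second case, $i<j$. Let $\Lambda$ be the affine span of the images of these lines. By maximality, the image of every exceptional line meets $\Lambda$ or is parallel to it.

The space $\Lambda$ has at most $q^{2j}$ points and at most $q^{2j}$ directions. Each point lies on fewer than $j$ exceptional lines, by (P3) and the first case. Each direction belongs to at most one client. So $L=jq^{2j}$ suffices. ∎

### 4.2 From Packing Inequalities to Hardness

Put $T'=(1-3\delta)T$. For a center $x$, define the *level* of a word $y$, and the set of words near $x$, by
$$s_x(y)=\|\iota(y)-x\|_p^p/T',\qquad B_x=\{y\in F:s_x(y)<2\}.$$

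**Fact 4.2.** *Every nonempty $S\subseteq B_x$ satisfies $|\operatorname{var}S|\ge T'\dim S$.*

*Proof.* By (P1), it suffices to show that $\dim B_x<K$. Suppose $B_x$ contains $K+1$ independent words. They vary in at least $(1-2\delta)TK$ positions. Each such position contributes at least $2K/(K+1)$ to the sum of $\|\iota(y)-x\|_p^p$. Their average level is thus at least
$$2\cdot\frac{1-2\delta}{1-3\delta}\Big(\frac K{K+1}\Big)^2\ge2,$$
a contradiction. ∎

**Definition 4.3.** Let $w:[0,2]\to[0,\infty)$ be bounded with positive integral. Put $W(s)=\int_s^2w$ for $s\le2$, and $W(s)=0$ for $s>2$. We call $w$ a *packing weight for $\ell_p$* if, for every $\delta$, every $F$ satisfying (P1) and (P2), and every center $x$,
$$\sum_{y\in F}W(s_x(y))\le W(0).$$

In other words, as measured by $W$, no center is worth more than one placed exactly on a word.

**Theorem 4.4.** *Let $w$ be a packing weight for $\ell_p$, and let $\Phi(s)=(1+s/\rho)^{z/p}$. In $O(\log n)$ dimensions, the continuous objective with parameters $p,z$ is NP-hard, under randomized reductions, to approximate within any constant less than*
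$$\alpha(w)=1+\frac{\big(0.9\,W(0)\big)^{11}}{\Big(\int_0^2w(s)^{1.1}\,\Phi'(s)^{-0.1}\,ds\Big)^{10}}.$$
*For $p=1$, the same holds in the Hamming metric.*

*Proof.*

**Construction.** Take $\delta$ sufficiently small. Apply Theorems 2.1 and 3.4 with $\varepsilon=\delta/m^2$. Output the $n$ client points and $k=\lfloor(0.1+\delta)n_0\rfloor$. The dimension is $qmT=O(\log n)$. We measure the cost of serving $a$ from $x$ as $(\Delta(a,x)/\rho)^{z/p}$, which only rescales the objective.

**Completeness.** Place centers at the images of the words supplied by Theorem 3.4. All but $3\varepsilon n$ clients have cost at most $1$. Every client has $\Delta\le2m$ to every center, and hence cost at most $4m^2$. The average cost is at most $1+12\delta$.

**Soundness.** Fix centers $x_1,\dots,x_k$. Define
$$s(y)=\min_is_{x_i}(y),\qquad\mu(t)=1-\frac{|\{y\in F:s(y)\le t\}|}{n_0}.$$
By Lemma 4.1, all but $kL=o(n)$ clients have cost at least
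$$\Phi\big(\min\{2,\min_ys(y)\}\big)-O(\sqrt\delta),$$
where $y$ ranges over the client's members. For each $t$, Theorem 3.4 shows that at least a $\mu(t)^{11}-5\delta$ fraction of the clients have $s(y)>t$ for every member. The average cost is therefore at least
$$1+\int_0^2\Phi'(t)\mu(t)^{11}\,dt-O(\sqrt\delta).$$

Summing the packing inequality over the centers gives
$$n_0\int_0^2w(t)(1-\mu(t))\,dt=\sum_{y\in F}W(s(y))\le kW(0).$$
Combining this with Hölder's inequality,
$$(0.9-\delta)W(0)\le\int w\mu\le\Big(\int\Phi'\mu^{11}\Big)^{1/11}\Big(\int w^{1.1}(\Phi')^{-0.1}\Big)^{10/11}.$$
So the average cost is at least $\alpha(w)-O(\sqrt\delta)$.

For $p=1$, the points and the centers in the completeness case are Boolean. Optimal Hamming centers for Boolean points may be taken to be Boolean, and the two metrics agree on Boolean vectors. This gives the last assertion. ∎

### 4.3 The $\ell_1$- and Hamming Metrics

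**Lemma 4.5.** *Let $f:[0,1]\to(0,\infty)$ be nondecreasing. Define $w(s)=10f(s)$ for $s<1$ and $w(s)=f(2-s)$ for $s\ge1$. Then $w$ is a packing weight for $\ell_1$.*

*Proof.* We first show that $B_x$ contains no minimal dependent set $Z$ of size $j\ge4$.

The dependency on such a set has all coefficients nonzero. So if $j-1$ of its words agree at a position, all $j$ agree there. At each position of $\operatorname{var}Z$, every symbol therefore occurs at most $j-2$ times. It follows that two disjoint pairs of words disagree at that position, which then contributes at least $4$ to the total distance to $x$. Since $\dim Z=j-2$, Fact 4.2 gives
$$\sum_{y\in Z}s_x(y)\ge4(j-2)\ge2j,$$
contradicting $Z\subseteq B_x$.

Now choose an affine basis $I$ of $B_x$ greedily, in nondecreasing order of level. Each rejected word is collinear with a pair of earlier words of $I$. Distinct pairs arising in this way are disjoint. Indeed, if rejected words $y,y'$ used the pairs $\{u,v\}$ and $\{u,v'\}$, then $\{y,v,y',v'\}$ would be a minimal dependent set of size four. By (P2), each pair accounts for at most nine rejected words.

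Put $g_y=2-s_x(y)>0$. Let $n_y=10$ if $y$ is the later word of one of these pairs, and $n_y=1$ otherwise. Then
$$\sum_{y\in B_x}W(s_x(y))\le\sum_{y\in I}n_yW(2-g_y).\tag{7}$$
Each position of $\operatorname{var}I$ contributes at least $2$ to the total distance from $I$ to $x$. Thus $\sum_Is_x(y)\ge2(|I|-1)$, that is, $\sum_Ig_y\le2$.

Let $H(t)=\int_0^tf$. This function is convex and vanishes at $0$, so it is superadditive. We have
$$W(2-g)=\begin{cases}H(g),&g\le1,\\ 11H(1)-10H(2-g),&g\ge1.\end{cases}$$

Suppose the first word of $I$ has $g\ge1$. The other values $g_y$ sum to at most $2-g$, so (7) is at most $W(2-g)+10H(2-g)=11H(1)$.

Otherwise every $g_y$ is below $1$. The later word of each pair has the smaller value, so $\sum n_yg_y\le5.5\sum g_y\le11$. Using $H(g)\le gH(1)$, we again bound (7) by $11H(1)=W(0)$. ∎

*Proof of Theorem 1.1 for the $\ell_1$- and Hamming metrics.* For $k$-median we have $\Phi'=1$. Taking $f=1$ gives
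$$\alpha(w)=1+\frac{9.9^{11}}{(10^{1.1}+1)^{10}}>1.4168.$$

For $k$-means we have $\Phi'(s)=2(1+s)$. Take $f(t)=1+t$, so that $W(0)=16.5$. The integral in Theorem 4.4 is
$$2^{-0.1}\left(1.5\cdot10^{1.1}+\int_0^1(1+t)\Big(\frac{1+t}{3-t}\Big)^{0.1}dt\right).$$
We have $\int_0^1\frac{(1+t)^2}{3-t}\,dt=16\ln1.5-5.5<1$. Jensen's inequality for the density $(1+t)/1.5$ therefore bounds the last integral by $1.5\,(2/3)^{0.1}$. Hence
$$\alpha(w)\ge1+\frac{3\cdot9.9^{11}}{\big(10^{1.1}+(2/3)^{0.1}\big)^{10}}>2.287.\qquad∎$$

### 4.4 The Euclidean Metric

In Euclidean space, a center can gain by moving partway toward several words. We analyze this by assigning a *load* $c_y>0$ to each word. Write $c(S)=\sum_{y\in S}c_y$ and
$$G(S)=c(S)-\frac{\sum_{y\in S}c_y^2}{c(S)}.$$
This is the optimal weighted $1$-means cost of distinct standard basis vectors carrying these loads.

Our goal is Lemma 4.7. It says that any loaded subset of $B_x$ costs at least as much as a simplex on $r$ of its words, plus $1.6$ for each unit of the remaining load. We start with a statement about Hamming distances.

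**Lemma 4.6.** *Let $S\subseteq\mathbb F_q^J$ have at most $r$ points on each axis-parallel line, and let $c(S)=1$. Let $A$ consist of the $\min\{r,|S|\}$ heaviest points. For independent $y,y'\sim c$,*
$$\mathbb E\,\|y-y'\|_0\ge G(A)+1.6\,c(S\setminus A).$$

*Proof.* The case $|S|\le r$ is immediate. Otherwise, order the loads as $c_1\ge c_2\ge\cdots$, and put
$$M=c(A),\qquad R=1-M,\qquad \eta=\frac1M\sum_{i\le r}c_i(c_i-c_r),\qquad\pi=\Pr[\|y-y'\|_0\ge2].$$
We have $\mathbb E\|y-y'\|_0\ge1-\sum_ic_i^2+\pi$ and $\sum_{i>r}c_i^2\le Rc_r$. It follows that
$$\mathbb E\|y-y'\|_0-G(A)\ge R(1+\eta)+\pi.$$
So it suffices to prove $\pi\ge R(0.6-\eta)$.

Choose $u\in S$ minimizing the total load $t$ at distance at least $2$ from $u$. Then $\pi\ge t$, so we may assume $t\le0.6R$. Let $B$ be the set of points of $S$ within distance $1$ of $u$. It has load $1-t$.

A point $v\in B\setminus\{u\}$ is at distance $2$ from all points of $B$ off the axis-parallel line through $u$ and $v$. Those points have load at least $R-t$. A point outside $B$ is within distance $1$ of at most two points of $B$. Therefore
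$$\pi\ge P(t):=(1-t-c_1)(R-t)+2t(1-t-c_1-c_2).$$
The polynomial $P$ is concave, so we need only check $t=0$ and $t=0.6R$.

Write $b_i=c_i-c_r$, and note that $\eta\ge(b_1^2+b_2^2)/M$. By the AM–GM inequality,
$$c_1=b_1+c_r\le\eta+\tfrac M4+\tfrac M{11}\le\eta+0.4,$$
$$1.6c_1+1.2c_2=1.2b_1+0.8b_2+0.4(c_1+c_2+5c_r)\le\eta+0.52M+0.4M.$$
Hence
$$P(0)=R(1-c_1)\ge R(0.6-\eta),$$
$$P(0.6R)=R(0.64+0.96M-1.6c_1-1.2c_2)\ge R(0.6-\eta).\qquad∎$$

The next proof fixes one position at a time, as in list-decoding arguments based on generalized Hamming weights [GGR11].

**Lemma 4.7.** *Let $p=2$. For every nonempty $S\subseteq B_x$ with positive loads, there is a nonempty $A\subseteq S$ with $|A|\le r$ such that*
$$\sum_{y\in S}c_ys_x(y)\ge G(A)+1.6\,c(S\setminus A).$$

*Proof.* A position $\omega$ divides any $S'\subseteq S$ into classes according to the symbol at $\omega$. If the class loads are $b_1,b_2,\dots$, define
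$$G_\omega(S')=c(S')-\frac{\sum_lb_l^2}{c(S')}=\min_{u\in\mathbb R^q}\sum_{y\in S'}c_y\|e_{y_\omega}-u\|_2^2.$$
The second expression shows that $G_\omega$ is monotone in $S'$.

*A chain of classes.* Start with $S_0=S$. While $S_{i-1}$ has at least two words, choose $\omega_i\in\operatorname{var}S_{i-1}$ minimizing $G_\omega(S)$, and let $S_i$ be the heaviest class of $S_{i-1}$ at $\omega_i$. The process ends at a singleton $S_J$. Put
$$t_i=G_{\omega_i}(S),\quad d_i=\dim S_{i-1}-\dim S_i\ge1,\quad\mu_i=c(S_i),\quad\beta_i=\mu_{i-1}-\mu_i.$$
The sets $\operatorname{var}S_i$ are nested, so $0=:t_0\le t_1\le\dots\le t_J$. By Fact 4.2, at least $T'\dim S_{i-1}$ positions have $G_\omega(S)\ge t_i$. Consequently,
$$\sum_yc_ys_x(y)\ge\frac1{T'}\sum_\omega G_\omega(S)\ge\sum_i(t_i-t_{i-1})\dim S_{i-1}=\sum_id_it_i.$$
We show that the last sum is at least $G(A)+1.6\,c(S\setminus A)$ for a suitable $A$.

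*Removing unbalanced steps.* We always have
$$t_i\ge G_{\omega_i}(S_{i-1})\ge2\beta_i\mu_i/\mu_{i-1}.$$
A step with $\mu_i\ge0.8\mu_{i-1}$ thus pays $1.6$ for each unit of load that it removes. If every step is of this kind, take $A=S_J$.

Otherwise, discard the initial run of such steps and the words they remove. Rename the remaining set $S$, renumber the steps, and rescale. We now have
$$\mu_0=1,\qquad\mu_1<0.8,\qquad t_1\le\dots\le t_J,\qquad t_i\ge G_{\omega_i}(S).$$

*Case 1: every $d_i$ equals $1$.* The coordinates $\omega_1,\dots,\omega_J$ are affine functions on the $J$-dimensional span of $\lambda(S)$. Fixing them in turn cuts this span down to a point, so together they form an affine bijection onto $\mathbb F_q^J$. By (P2), the image of $S$ has at most $r$ points on each axis-parallel line. Since $G_\omega(S)=\Pr[y_\omega\ne y'_\omega]$, Lemma 4.6 gives the required bound on $\sum_it_i$.

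*Case 2: some $d_i\ge2$.* If $d_J\ge2$, set $l=J$. If $d_J=1$, set $l=J-1$. In both cases $l\ge1$, and we take $A=S_l$.

In the first case $A$ is a singleton and $G(A)=0$. In the second case $A$ has dimension $1$, so $|A|\le r$. Its words then have distinct symbols at $\omega_J$, which gives $t_J\ge G(A)$. Using the extra term supplied by $d_i\ge2$, we get
$$\sum_id_it_i\ge G(A)+2t_1+\sum_{i=2}^lt_i.\tag{8}$$

At $\omega_i$, the classes of $S_{i-1}$ have load at most $\mu_i$ each and $\mu_{i-1}$ in total. The rest of $S$ has load $1-\mu_{i-1}$. Thus
$$t_i\ge1-\mu_i\mu_{i-1}-2\mu_i(1-\mu_{i-1})-(1-\mu_{i-1})^2=\beta_i(2-\mu_{i-1}).$$
Write $\mu=\mu_1$. The last bound gives
$$\sum_{i=2}^l(1.6\beta_i-t_i)\le\mu\max\{\mu-0.4,0\}.$$
By (8), it remains to show that
$$2t_1-1.6(1-\mu)\ge\mu\max\{\mu-0.4,0\}.$$
For $\mu\le0.5$, use $t_1\ge1-\mu$. The left side is then at least $0.2$, and the right side is at most $0.05$. For $0.5\le\mu<0.8$, use $t_1\ge2\mu(1-\mu)$. The left side then exceeds the right side by at least $(4-5\mu)(\mu-0.4)\ge0$. ∎

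We now choose the weight. Let
$$\varphi_0(c)=0.9c+(1-c)\Big(\frac{(1+\sqrt c)^2}{11}-\frac1{10}\Big),\qquad u_0=0.218,\qquad s_0=\frac{\varphi_0(u_0^2)}{u_0^2}=1.59878\ldots$$
Define $\varphi(c)=s_0c$ on $[0,u_0^2]$ and $\varphi(c)=\varphi_0(c)$ on $[u_0^2,1]$. The derivative
$$\varphi_0'(u^2)=1+\frac{1/u-3u-2u^2}{11}$$
decreases from less than $1.35$ to $7/11$ as $u$ goes from $u_0$ to $1$. Hence $\varphi$ is concave and increasing, with $\varphi(1)=0.9$ and $\varphi(c)\le1.6c$.

**Lemma 4.8.** *If $1\le|A|\le11$ and all loads lie in $(0,1]$, then $\sum_{y\in A}\varphi(c_y)\le G(A)+0.9$.*

*Proof.* Pad with zeros to get $11$ loads $c_1\ge\dots\ge c_{11}$. Put $C=\sum c_i$ and $Q=\sum c_i^2$. The case $C=11$ is immediate. For $1\le C<11$, let
$$\psi_C(c)=0.9c+(1-c)\Big(\frac cC+\frac1{11-C}-\frac1{10}\Big).$$
Cauchy–Schwarz gives $\frac cC+\frac1{11-C}\ge\frac{(1+\sqrt c)^2}{11}$, so $\psi_C\ge\varphi_0$ on $[0,1]$. Since $\psi_C$ is concave and $\psi_C(0)\ge0$, it follows that $\psi_C\ge\varphi$. Direct summation gives $\sum_i\psi_C(c_i)=C-Q/C+0.9$, as required.

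For $C<1$, use $\varphi(c)\le\psi_1(c)=1.9c-c^2$ to obtain
$$G(A)+0.9-\sum_i\varphi(c_i)\ge(1-C)(0.9-Q/C).$$
This suffices if $Q/C\le0.9$. Otherwise $c_1\ge Q/C>0.9$, and
$$G(A)\ge2c_1(C-c_1)/C\ge1.8(C-c_1)\ge\sum_{i>1}\varphi(c_i).$$
Since $\varphi(c_1)\le0.9$, the lemma follows. ∎

*Proof of Theorem 1.1 for the $\ell_2$-metric.* Let $w(s)$ be the measure of the set $\{c\in[0,1]:\varphi'(c)>s\}$. By concavity,
$$W(s)=\int_0^1\max\{\varphi'(c)-s,0\}\,dc=\varphi(w(s))-s\,w(s),\qquad W(0)=0.9.$$

Fix a center $x$. Give each word the load $c_y=w(s_x(y))$, and let $S\subseteq B_x$ be the set of words with positive load. If $S$ is empty, the packing inequality is trivial. Otherwise, Lemmas 4.7 and 4.8 give
$$\sum_{y\in F}W(s_x(y))=\sum_{y\in S}\big(\varphi(c_y)-c_ys_x(y)\big)\le\sum_{y\in A}\varphi(c_y)-G(A)+\sum_{y\in S\setminus A}\big(\varphi(c_y)-1.6c_y\big)\le0.9.$$
Thus $w$ is a packing weight for $\ell_2$.

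To evaluate $\alpha(w)$, let $\xi=\varphi'(u^2)$, where $u\in[0,1]$ has density $2.2u^{1.2}$. Then $\Pr[\xi>s]=w(s)^{1.1}$. Integrating powers of $u$ gives
$$\mathbb E\xi=s_0u_0^{2.2}+\Big[u^{1.2}\Big(\frac16+u-\frac{3u^2}{16}-\frac{2u^3}{21}\Big)\Big]_{u_0}^1=0.87971\ldots,$$
$$\mathbb E\xi^2=s_0^2u_0^{2.2}+\frac1{55}\int_{u_0}^1u^{1.2}\Big(\frac1u+11-3u-2u^2\Big)^2du=0.8180\ldots$$
In particular, $\operatorname{Var}\xi<0.045$.

For $k$-means we have $\Phi'=1.1$, and so
$$\alpha(w)=1+\frac{1.1\cdot0.81^{11}}{(\mathbb E\xi)^{10}}\ge1+\frac{1.1\cdot0.81^{11}}{0.87972^{10}}>1.3901.$$

For $k$-median we have $\Phi'(s)=0.55(1+1.1s)^{-1/2}$. Let
$$H(s)=\int_0^s(1+1.1t)^{0.05}\,dt=\frac{(1+1.1s)^{1.05}-1}{1.155}.$$
We have $\xi\ge7/11$, and $H''\le0.034$ on $[7/11,\infty)$. Taylor's theorem gives
$$\mathbb EH(\xi)\le H(\mathbb E\xi)+0.017\operatorname{Var}\xi<0.8965+0.0008=0.8973.$$
Therefore
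$$\alpha(w)=1+\frac{0.55\cdot0.81^{11}}{(\mathbb EH(\xi))^{10}}\ge1+\frac{0.55\cdot0.81^{11}}{0.8973^{10}}>1.16.\qquad∎$$

## 5 NP-Hardness of 11-Hypergraph Vertex Coverage

We prove Theorem 2.1 for completeness. The argument is the standard long-code reduction [KKMO07] with a pairwise independent test [AM09, AL24]. It uses two external results.

**Theorem 5.1** (Unique Games Theorem, [Ope26, Theorem 1.1]). *For every $\gamma\in(0,1/2)$ there is an alphabet $[L]$ for which the following problem is NP-hard. The input is a bipartite graph with a permutation $\pi_{ab}$ of $[L]$ on each edge $(a,b)$. A labeling $\sigma$ satisfies the edge if $\pi_{ab}(\sigma(b))=\sigma(a)$. The task is to distinguish whether some labeling satisfies at least a $1-\gamma$ fraction of the edges, or every labeling satisfies at most a $\gamma$ fraction.*

**Theorem 5.2** ([Mos10]; a special case of the form stated in [AM09]). *Let $\nu$ be a pairwise independent distribution on $\{0,1\}^r$ with full support and equal marginals. For every $\eta>0$ there are $\tau,d>0$ such that the following holds for all $L$. Let $x^1,\dots,x^r$ be the rows of a matrix with $L$ independent columns drawn from $\nu$. If every degree-$d$ influence of $f:\{0,1\}^L\to[0,1]$ is less than $\tau$, then*
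$$\Big|\mathbb E\prod_if(x^i)-(\mathbb Ef(x^1))^r\Big|\le\eta.$$

*Proof of Theorem 2.1.*

**Construction.** Fix a rational $0<\eta\le\varepsilon/4$. On $\{0,1\}^{11}$, give the all-ones vector probability $1/100$ and each unit vector probability $9/100$. This distribution is pairwise independent, with marginals $1/10$. Let $\nu$ be its mixture with the product distribution having the same marginals, the latter with weight $\eta$. Then Theorem 5.2 applies to $\nu$, and $\nu(\mathbf 0)\le\eta$. Let $\tau,d$ be as in that theorem. Take a Unique Games instance with
$$\gamma\le\min\{\eta/11,\ \eta\tau^2/(4d)\}.$$

For each right vertex $b$ and each $x\in\{0,1\}^L$, put $B\cdot\deg(b)\cdot9^{L-\|x\|_0}$ copies of $(b,x)$ in $V$, where $B\ge r^2/\eta$ is an integer. Increasing $B$ makes $N$ as large as needed.

To sample a tuple, choose the left endpoint $a$ of a random edge and independent random neighbors $b_1,\dots,b_r$ of $a$. Draw $x^1,\dots,x^r$ as in Theorem 5.2. Let $v_i$ be a random copy of $(b_i,x^i\circ\pi_{ab_i})$. Each $v_i$ is uniform in $V$. Finally, condition on the $v_i$ being distinct. This changes the distribution by at most $\eta$ in total variation, so we analyze the unconditioned distribution.

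**Completeness.** Let $\sigma$ satisfy a $1-\gamma$ fraction of the edges. Let $U$ consist of all copies of pairs $(b,x)$ with $x_{\sigma(b)}=1$. Then $|U|=N/10$. The tuple meets $U$ whenever all $r$ edges are satisfied and column $\sigma(a)$ is nonzero. This fails with probability at most $11\gamma+\eta\le2\eta$.

**Soundness.** Given $f$, let $f_b(x)$ be its average over the copies of $(b,x)$. Let $f_a(x)=\mathbb E_{b\sim a}f_b(x\circ\pi_{ab})$. Then
$$\mathbb E\prod_if(v_i)=\mathbb E_a\,\mathbb E\prod_if_a(x^i).$$

Call $a$ *influential* if $f_a$ has a coordinate $j$ of degree-$d$ influence at least $\tau$, and in that case label $a$ by $j$. By convexity of influences, for at least a $\tau/2$ fraction of the neighbors $b$, the coordinate $\pi_{ab}^{-1}(j)$ has degree-$d$ influence at least $\tau/2$ in $f_b$. Each $f_b$ has at most $2d/\tau$ such coordinates. Label $b$ by a random one of them, if any exists.

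This labeling satisfies an expected fraction at least $\Pr[a\text{ is influential}]\cdot\tau^2/(4d)$ of the edges. So $a$ is influential with probability at most $\eta$. Theorem 5.2 and Jensen's inequality now give
$$\mathbb E\prod_if(v_i)\ge\mathbb E_a(\mathbb Ef_a)^r-2\eta\ge(\mathbb E_vf(v))^r-2\eta.$$
In both cases, the total error after conditioning is at most $3\eta<\varepsilon$. ∎

## 6 Open Problems

Lemma 3.3 uses randomness to keep the number of marked words on each line small while preserving soundness. We do not know an explicit replacement for it.

**Open Problem 6.1.** Does Theorem 1.1 hold under deterministic reductions?

Our Euclidean packing weight was chosen to keep the calculation short, and we do not claim that it is optimal. We expect that a substantially larger factor will require a different starting problem.

**Open Problem 6.2.** What is the approximation threshold of continuous Euclidean $k$-means? In particular, is it NP-hard to approximate within $3/2$?
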